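\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\real}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{\bf Classification of blow-up and generic self-similarity for a quasilinear diffusion equation with source}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the finite time blow-up of non-negative solutions to
$$
u_t=\Delta u^m+u^p, \qquad (x,t)\in\real^N\times(0,T),
$$
for any $N\geq1$, any $p>1$ with $(N-2)p<N+2$, and $m>1$ sufficiently close to one. No symmetry or monotonicity is assumed. We prove that \emph{every solution is asymptotically self-similar at every blow-up point} and that, up to rotations, there are exactly $N+1$ profiles. Only the radially decreasing one is \emph{generic}: an open and dense subset of the data leading to blow-up produce a single blow-up point, with this profile and with a universal singularity $L|x-a|^{-2/(p-m)}$ at the final time. We also show that the blow-up set is \emph{countably $(N-1)$-rectifiable}, unless it is the whole space. Up to rotations, the classification extends to the source $|x|^{\sigma}u^p$ at blow-up points other than the origin. No Lyapunov functional is known for this problem. The proofs rely instead on a reduction to a matrix Riccati equation.
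\end{abstract}

\section{Introduction}

This paper describes how general solutions to the porous medium equation with source
\begin{equation}\label{eq1}
u_t=\Delta u^m+u^p, \qquad (x,t)\in\real^N\times(0,T),
\end{equation}
become unbounded, in any dimension $N\geq1$ and in the range
\begin{equation}\label{range}
1<p<p_S:=\left\{\begin{array}{ll}\frac{N+2}{N-2}, & N\geq3,\\ +\infty, & N\in\{1,2\},\end{array}\right. \qquad 1<m\leq m_0,
\end{equation}
where $m_0=m_0(N,p)\in(1,p)$ is a number produced by the proofs. We also draw a consequence for the weighted equation
\begin{equation}\label{eqw}
u_t=\Delta u^m+|x|^{\sigma}u^p.
\end{equation}
A \emph{solution} to Eq. \eqref{eq1} will be a non-negative continuous weak solution which is bounded on $\real^N\times I$ for every compact $I\subset(0,T)$. Its \emph{blow-up set} $\Sigma(u)$ consists of the points $a\in\real^N$ such that $u(x_n,t_n)\to\infty$ along some sequence $(x_n,t_n)\to(a,T)$.

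Three questions are basic in the study of blow-up: what a solution looks like near a blow-up point, which behavior is typical, and how large $\Sigma(u)$ can be. For $m=1$ and $p<p_S$ they led to a classical theory, presented in \cite{QS}. It starts from the monotone energy of Giga and Kohn \cite{GK85, GK89}, which shows that blow-up is asymptotically self-similar, with a constant profile. The next order was classified in \cite{FK92, FL93, V93a}, and Vel\'azquez \cite{V93b} proved that the blow-up set of a non-constant solution has dimension at most $N-1$. Single point blow-up with a logarithmically corrected profile is stable \cite{MZ97, FMZ00}, and Herrero and Vel\'azquez \cite{HV92} showed that it is generic in dimension one.

Much less is known for $m>1$. When $p=m$ the rescaled equation is still a gradient flow, and Cort\'azar, del Pino and Elgueta \cite{CdPE02} described the blow-up of general compactly supported solutions. When $p>m$ no analogue of the Giga-Kohn energy is available. Blow-up rates hold without symmetry in some ranges of exponents \cite{AT05, AS10}. Convergence to a self-similar profile, however, has been obtained by counting intersections, a technique restricted to one-dimensional or radial solutions, see \cite[Chapter IV]{S4} and \cite{G95}. Iagar and S\'anchez \cite{IS24} constructed and counted radial profiles for Eq. \eqref{eqw}, including $\sigma=0$. They asked about the stability of these profiles and about their basins of attraction among general, non-radial solutions. The corresponding convergence problem for $p<m$ and $\sigma>0$ is listed as open in \cite{FIS26}. To our knowledge, none of the three questions above had been answered for general solutions to Eq. \eqref{eq1} in dimension $N\geq2$, for any pair $p>m>1$. We answer all of them in the range \eqref{range}.

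\medskip

\noindent\textbf{Self-similar solutions.} Set
$$
\alpha=\frac{1}{p-1}, \qquad \beta=\frac{p-m}{2(p-1)}, \qquad \eps=1-2\beta=\frac{m-1}{p-1}, \qquad \kappa=\alpha^{\alpha}.
$$
The function $(T-t)^{-\alpha}f(x(T-t)^{-\beta})$ solves Eq. \eqref{eq1} if and only if the profile $f=f(\xi)$ solves
\begin{equation}\label{profile}
\Delta f^m-\beta\xi\cdot\nabla f-\alpha f+f^p=0.
\end{equation}
One solution is $f_0\equiv\kappa$. Moreover, by \cite[Theorems 3 and 4, Section IV.1.4]{S4} (see also \cite{IS24}), if $1<m<p$ and $(k-2)p<m(k+2)$, then \eqref{profile} has a positive, radially decreasing solution $f_k(|\xi|)$ in $\real^k$, with
\begin{equation}\label{tail}
f_k(r)\sim L_kr^{-2/(p-m)} \qquad {\rm as} \ r\to\infty, \qquad L_k>0.
\end{equation}
We fix one such profile for each $k=1,\ldots,N$. If $\Pi$ is an orthogonal projection of $\real^N$ of rank $k$, then $f_k(|\Pi\xi|)$ solves \eqref{profile} in $\real^N$.

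\medskip

\noindent\textbf{Main results.} Our first theorem shows that these profiles account for all blow-up.

\begin{theorem}[Classification]\label{th.class}
Let $N\geq1$ and $1<p<p_S$. There is $m_0=m_0(N,p)\in(1,p)$ such that the following holds for $1<m\leq m_0$.

(a) For any solution $u$ to Eq. \eqref{eq1} and any $a\in\Sigma(u)$ there is a unique orthogonal projection $\Pi$, of rank $k\in\{0,\ldots,N\}$, such that
$$
\lim_{t\to T}(T-t)^{\alpha}u\big(a+(T-t)^{\beta}\xi,t\big)=f_k(|\Pi\xi|),
$$
locally uniformly in $\xi\in\real^N$.

(b) The functions $f_k(|\Pi\xi|)$ are the only non-trivial, non-negative, bounded solutions to \eqref{profile} in $\real^N$. In particular, each $f_k$ is unique.
\end{theorem}

We call $k$ the \emph{rank} of the blow-up point $a$. The next theorem describes the basin of attraction of $f_N$. Let $\mathcal{C}$ be the set of non-negative continuous functions on $\real^N$ vanishing at infinity, with the uniform norm, and let $T(u_0)$ be the maximal existence time of the solution with initial condition $u_0$.

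\begin{theorem}[Generic blow-up]\label{th.gen}
Assume \eqref{range}. Let $\mathcal{G}$ be the set of $u_0\in\mathcal{C}$ for which $T=T(u_0)<\infty$ and $\Sigma(u)$ is a single point $a$, of rank $N$. Then $\mathcal{G}$ is open in $\mathcal{C}$ and dense in $\{u_0\in\mathcal{C}:T(u_0)<\infty\}$. If $u_0\in\mathcal{G}$, then $u(x,T):=\lim_{t\to T}u(x,t)$ exists for $x\neq a$ and
\begin{equation}\label{final}
\lim_{x\to a}|x-a|^{2/(p-m)}u(x,T)=L_N.
\end{equation}
\end{theorem}

Since $\mathcal{G}$ is open, the same holds within the compactly supported data. Thus a typical singularity becomes radially symmetric and, to leading order, depends on the initial condition only through its time and place. For arbitrary solutions we obtain the following.

\begin{theorem}[The blow-up set]\label{th.set}
Assume \eqref{range} and let $u$ be a solution to Eq. \eqref{eq1}. Then either $\Sigma(u)=\real^N$, or $\Sigma(u)$ is contained in a countable union of $(N-1)$-dimensional Lipschitz graphs. For $1\leq k\leq N$, the points of rank $k$ lie in a countable union of $(N-k)$-dimensional Lipschitz graphs, and the points of rank $N$ are isolated in $\Sigma(u)$.
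\end{theorem}

If $u_0\in\mathcal{C}$, then $\Sigma(u)$ is compact (see Lemma \ref{lem.cont}), so its Hausdorff dimension is at most $N-1$. Our last result is local and involves no initial or boundary conditions.

\begin{theorem}[Weighted source]\label{th.weight}
Assume \eqref{range} and let $\sigma\in\real$. Let $u\geq0$ be a continuous weak solution to Eq. \eqref{eqw} in $\Omega\times(0,T)$, with $\Omega\subset\real^N\setminus\{0\}$ open. Let $a\in\Omega$ be a blow-up point and $K=|a|^{\sigma}$. Then there is $k\in\{0,\ldots,N\}$ such that, for every $R>0$,
$$
\lim_{t\to T}\ \min_{{\rm rank}\,\Pi=k}\ \max_{|\xi|\leq R}\Big|(T-t)^{\alpha}u\big(a+(T-t)^{\beta}\xi,t\big)-K^{-\alpha}f_k\big(K^{\eps/2}|\Pi\xi|\big)\Big|=0.
$$
\end{theorem}

\noindent\textbf{A remark on the range of exponents.} Some restriction on $m$ is necessary in Theorem \ref{th.class}, since non-monotone profiles exist when $m<p<2m-1$, see \cite[Section IV.1.4]{S4} and \cite{IS24}. Our $m_0$ comes from a compactness argument and is not explicit. We do not know whether Theorem \ref{th.class} holds for all $m\leq(p+1)/2$, or whether Theorem \ref{th.gen} persists in the range with multiple radial profiles. Blow-up at the origin for $\sigma\neq0$ is not treated here.

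\medskip

\noindent\textbf{Ideas of the proofs.} The results do not follow from the case $m=1$ by continuity. For $m=1$ the profiles $f_1,\ldots,f_N$ do not exist. For $m>1$ the perturbation acts on the highest order term, and it is not small where the rescaled solution is close to zero. We use the semilinear theory only to confine rescaled solutions near the constant profile on a large ball. There we estimate the \emph{difference of two solutions} in a weighted $L^1$ norm, which is insensitive to the degeneracy. This difference is controlled by its projection on the quadratic Hermite polynomials. The projection of each solution is a symmetric matrix $A$ that approximately solves
$$
A'=\eps A-A^2.
$$
The equilibria $\eps\Pi$ of this equation correspond to the profiles $f_k(|\Pi\xi|)$. When two solutions are compared, the error is proportional to their distance, and this yields exact uniqueness and convergence. It also shows that a non-generic blow-up imposes one more condition than the blow-up time and points can absorb.

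The spectral splitting and, for $\eps=0$, the Riccati equation go back to \cite{FK92, FL93, V93a}. Differences of blow-up solutions were studied for $m=1$ in \cite{FZ00}, and the use of Liouville theorems to obtain uniform estimates comes from \cite{MZ98, FMZ00, PQS07}.

\medskip

\noindent\textbf{Organization of the paper.} Section \ref{sec.unif} contains estimates that are uniform as $m\to1$. The reduction to the Riccati equation is carried out in Section \ref{sec.diff}. The four theorems are then proved, in the order stated, in Sections \ref{sec.class}--\ref{sec.weight}.

\section{Self-similar variables. Some uniform estimates}\label{sec.unif}

We fix $N$ and $p\in(1,p_S)$. Unless stated otherwise, $C$ denotes constants depending only on $N$ and $p$. We take $1<m\leq m_1$, with $m_1$ so close to one that $m-1\leq4/(N+4)$ and $\eps\leq1/10$. Thus $9/20\leq\beta<1/2$.

We use the following standard facts, see \cite{VPME, S4}. The Cauchy problem with bounded continuous data is well posed and satisfies the comparison principle. Solutions are smooth where they are positive. On short time intervals they are limits of positive smooth solutions with bounded derivatives. Consequently, two solutions satisfy Kato's inequality
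\begin{equation}\label{Kato}
\partial_t(u-\tilde u)_+\leq\Delta(u^m-\tilde u^m)_++(u^p-\tilde u^p)_+
\end{equation}
in the sense of distributions. Eq. \eqref{eq1} is invariant under $u\mapsto\lambda^{\alpha}u(\lambda^{\beta}x,\lambda t)$.

Given $a\in\real^N$, we define $w=w_a$ by
\begin{equation}\label{simvar}
u(x,t)=\kappa(T-t)^{-\alpha}w(y,s), \qquad y=\frac{x-a}{\ell(T-t)^{\beta}}, \qquad s=-\log(T-t),
\end{equation}
where $\ell^2=m\kappa^{m-1}/(2\beta)$. Then
\begin{equation}\label{eqsim}
w_s=\frac{2\beta}{m}\Delta w^m-\beta y\cdot\nabla w+\alpha(w^p-w).
\end{equation}
Eq. \eqref{eqsim} is invariant under the \emph{recentering} $w\mapsto w(y+y_0e^{\beta s},s)$.

We need two Liouville theorems, valid for $m=1$ and $1<p<p_S$.
\begin{itemize}
\item Quittner \cite[Theorem 1]{Q21}: the equation $u_t=\Delta u+u^p$ has no positive classical solution in $\real^N\times\real$.
\item Merle and Zaag \cite[Theorem 1.4]{MZ98}: the non-negative bounded solutions in $\real^N\times\real$ to \eqref{eqsim} with $m=1$ are $0$, $1$ and $(1+e^{s-s_*})^{-\alpha}$, $s_*\in\real$.
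\end{itemize}
Compactness as $m\to1$ is provided by a Bernstein estimate, in the spirit of \cite{Ar69}.

\begin{lemma}\label{lem.lip}
If $u\leq K$ is a solution in $\real^N\times[0,1]$, then $|\nabla u|\leq C(K)t^{-1/2}$. Moreover, $|u(x,t)-u(x,t')|\leq C(K)|t-t'|^{1/2}$ for $t,t'\in[1/2,1]$. The constants do not depend on $m$.
\end{lemma}
\begin{proof}
By approximation we may assume that $u$ is smooth and positive, with bounded derivatives. Let $D(u)=mu^{m-1}$, $G=|\nabla u|^2$ and $\mathcal{P}=\partial_t-D\Delta-2D'\nabla u\cdot\nabla$. Since $|\nabla^2u|^2\geq(\Delta u)^2/N$,
\begin{equation*}
\begin{split}
\mathcal{P}G&=-2D|\nabla^2u|^2+2D'G\Delta u+2D''G^2+2pu^{p-1}G\\
&\leq\frac{(m-1)D}{u^2}\Big[\frac N2(m-1)+2(m-2)\Big]G^2+2pu^{p-1}G.
\end{split}
\end{equation*}
The bracket is non-positive because $m-1\leq4/(N+4)$. The function $h=u^{3-m}/(m(3-m))$ satisfies $\mathcal{P}h=-G+u^{p+2-m}/m$. Hence $\mathcal{P}(tG+\Lambda h)\leq C(K)$ for a large $\Lambda=\Lambda(K)$, and the maximum principle gives the gradient bound.

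The mollification of $u$ in $x$ at a scale $r\leq1$ is then $O(r)$-close to $u$ and has time derivative $O(1/r)$. We conclude by taking $r=|t-t'|^{1/2}$.
\end{proof}

\begin{lemma}\label{lem.rate}
If $m_1$ is close enough to one, every solution to Eq. \eqref{eq1} satisfies
$$
u(x,t)\leq C\big(t^{-\alpha}+(T-t)^{-\alpha}\big).
$$
\end{lemma}
\begin{proof}
Otherwise there are $m_n\to1$, solutions $u_n$ and times $t_n$ with $\mu_n(t_n)\min\{t_n,T_n-t_n\}>2n$, where $\mu_n(t)=\|u_n(t)\|_{\infty}^{p-1}$. By the doubling lemma \cite[Lemma 5.1]{PQS07}, we may also assume that $\mu_n(t)\leq2\mu_n(t_n)$ for $|t-t_n|\leq n/\mu_n(t_n)$. We rescale by $\lambda=1/\mu_n(t_n)$ around a point where $u_n(t_n)$ exceeds half of its supremum. By Lemma \ref{lem.lip}, a subsequence converges to a bounded non-trivial solution to $u_t=\Delta u+u^p$ in $\real^N\times\real$. This solution is positive, by uniqueness and the strong maximum principle, contradicting Quittner's theorem.
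\end{proof}

By these two lemmas there is $M=M(N,p)\geq2$ such that, for any solution and any $a$,
\begin{equation}\label{bounds}
0\leq w\leq M, \qquad |\nabla w|\leq M
\end{equation}
whenever $s\geq\log(4/T)$. The next lemma is a version of the non-degeneracy theorem of \cite{GK89}.

\begin{lemma}\label{lem.nondeg}
There is $R_0=R_0(N,p)$ with the following property. If $w_a(y,s)\leq4^{-\alpha}$ for $|y|\leq R_0$ at some time $s\geq\log(4/T)$, then $u(x,t)\leq Ce^{\alpha s}$ for $|x-a|\leq e^{-\beta s}$ and $T-e^{-s}\leq t<T$. In particular, $a\notin\Sigma(u)$.
\end{lemma}
\begin{proof}
After translating and scaling, $a=0$ and the time interval is $[-1,0)$. The function $U=u^{1-p}/(p-1)=|t|w^{1-p}$ takes values in $(0,\infty]$ and satisfies $U\geq M^{1-p}|t|$. Where it is finite,
\begin{equation}\label{eqU}
U_t=-1+m\big((p-1)U\big)^{-\eps}\Big[\Delta U-\frac{m+p-1}{p-1}\frac{|\nabla U|^2}{U}\Big].
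\end{equation}
Let $R\geq2$, $\psi=1-|x|^2/R^2$ and $\underline U=2|t|+\psi^3$. If $\ell R_0\geq2R$, then $U>\underline U$ on the parabolic boundary of $\{|x|<2R\}\times(-1,0)$.

At a first contact point we would have $U\leq3$, $|\psi|^3=|U-2|t||\leq CU$ and $U_t\leq-2$. We would also have $|\nabla U|^2\leq CR^{-2}\psi^4$ and $\Delta U\geq-CR^{-2}|\psi|$. Then \eqref{eqU} gives $U_t\geq-1-CR^{-2}U^{1/3-\eps}>-3/2$ for $R$ large, a contradiction. Hence $U\geq\psi^3\geq(3/4)^3$ for $|x|\leq1$.
\end{proof}

For $\delta\in(0,1/2)$, let $\cW_{\delta}(s_0)$ be the set of solutions to \eqref{eqsim} in $\real^N\times[s_0,\infty)$ that satisfy \eqref{bounds} and
$$
|w(y,s)-1|\leq\delta \qquad {\rm for} \ |y|\leq1/\delta, \ s\geq s_0.
$$

\begin{proposition}\label{prop.close}
For each $\delta$ there are $m(\delta)\in(1,\min\{m_1,1+\delta\})$ and $S=S(\delta)$ such that, if $m\leq m(\delta)$, then $w_a\in\cW_{\delta}(S-\log T)$ for every solution $u$ and every $a\in\Sigma(u)$.
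\end{proposition}
\begin{proof}
If not, there are $m_n\to1$, functions $w_n$ centered at blow-up points, and times $s_n$ with $s_n+\log T_n\to\infty$ at which the closeness to $1$ fails. A subsequence of $w_n(\cdot,s_n+\cdot)$ converges locally uniformly to a bounded solution $w\not\equiv1$ to \eqref{eqsim} with $m=1$ in $\real^N\times\real$. By the theorem of Merle and Zaag, $w\to0$ as $s\to\infty$. Then Lemma \ref{lem.nondeg} applies to $w_n$ for large $n$, which is a contradiction.
\end{proof}

\section{The difference of two solutions. A matrix Riccati equation}\label{sec.diff}

In this section $\eta$ denotes a positive quantity that depends only on $N$, $p$, $\delta$ and tends to zero with $\delta$. It may be enlarged from line to line, and $\delta$ is assumed to be small. We work in the Banach space $X$ with norm
$$
\|z\|=\int_{\real^N}|z(y)|e^{-\langle y\rangle}\,dy, \qquad \langle y\rangle=(1+|y|^2)^{1/2}.
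$$

The linearization of \eqref{eqsim} at $w=1$ is
$$
\cL=2\beta\cL_0+1, \qquad \cL_0=\Delta-\tfrac12y\cdot\nabla.
$$
It is self-adjoint in $L^2_{\rho}$, where $\rho=(4\pi)^{-N/2}e^{-|y|^2/4}$, and we write $\|\cdot\|_{\rho}$ for the norm of this space. The eigenvalues of $\cL$ are $1-j\beta$, $j\geq0$, and the eigenfunctions are the Hermite polynomials of degree $j$. The spectral projections $P_j$ are bounded on $X$. We set $Q_j=I-P_0-\cdots-P_j$.

Let $w$ and $\tilde w$ be solutions to \eqref{eqsim} satisfying \eqref{bounds}. Throughout, we write
$$
v=w-1, \qquad \tilde v=\tilde w-1, \qquad z=w-\tilde w.
$$
The choice $\tilde w\equiv1$ is always allowed. We have
\begin{equation}\label{eqz}
z_s=2\beta\Delta(dz)-\beta y\cdot\nabla z+cz, \qquad d=\frac{w^m-\tilde w^m}{mz}, \qquad c=\alpha\Big(\frac{w^p-\tilde w^p}{z}-1\Big).
\end{equation}
The coefficients $d\geq0$ and $c$ are bounded by $C$, and they are close to $1$ where $w$ and $\tilde w$ are. For the positive weights $\varphi$ used below, Kato's inequality gives
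\begin{equation}\label{Kato2}
\frac{d}{ds}\int|z|\varphi\,dy\leq\int|z|\big(\varphi_s+\beta y\cdot\nabla\varphi+C|\Delta\varphi|+C\varphi\big)\,dy.
\end{equation}
Take $\varphi=e^{-(1-\theta/8)\langle y\rangle}$, where $\theta\in[0,2]$ is the elapsed time. Then $\varphi_s=\langle y\rangle\varphi/8$ and $\beta y\cdot\nabla\varphi\leq-(\langle y\rangle-1)\varphi/4$. Therefore
\begin{equation}\label{gain}
\|z(s+\theta)\|\leq\int|z(y,s+\theta)|e^{-(1-\theta/8)\langle y\rangle}\,dy\leq C\|z(s)\|, \qquad 0\leq\theta\leq2.
\end{equation}

The same estimate holds for the linear flow. Together with interior regularity, it shows that $e^{\cL_0}$ is compact on $X$. By Mehler's formula $|e^{\cL_0}z(y)|\leq Ce^{|y|}\|z\|$, so the eigenfunctions of $e^{\cL_0}$ with non-zero eigenvalue belong to $L^2_{\rho}$. Hence the spectral radius of $e^{\cL_0}$ on $Q_jX$ is $e^{-(j+1)/2}$, and
\begin{equation}\label{decay}
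\|e^{\theta\cL}Q_jz\|\leq C_je^{(1-(j+0.9)\beta)\theta}\|z\|, \qquad \theta\geq0.
\end{equation}

\begin{lemma}\label{lem.point}
If \eqref{bounds} holds on $[s,s+2]$, then for $y_0\in\real^N$ and $1\leq\theta\leq2$,
$$
|v(y_0e^{\beta\theta},s+\theta)|\leq C\int|v(y,s)|e^{-|y-y_0|}\,dy.
$$
In particular, $|v(y,s+1)|\leq Ce^{|y|}\|v(s)\|$.
\end{lemma}
\begin{proof}
By recentering we may take $y_0=0$. Since $|v|\leq M$, only small values of $\|v(s)\|$ matter. For these, \eqref{gain} and the Lipschitz bound give $|v|\leq1/2$ in $\{|y|\leq2\}\times[s,s+2]$. There the linear equation $v_s=2\beta\,{\rm div}(w^{m-1}\nabla v)-\beta y\cdot\nabla v+cv$ is uniformly parabolic. The claim follows from the local $L^1$--$L^{\infty}$ estimate and \eqref{gain}.
\end{proof}

\begin{lemma}[Linearization]\label{lem.lin}
For any $m\leq m_1$ and $w,\tilde w\in\cW_{\delta}(s_0)$,
$$
\|z(s+1)-e^{\cL}z(s)\|\leq\eta\|z(s)\|, \qquad s\geq s_0.
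$$
\end{lemma}
\begin{proof}
Consider any sequence of such pairs, with $\delta_n\to0$, $m_n\leq m_1$ and $s=0$. By \eqref{gain} we may assume that $z_n(0)\neq0$, and we normalize the solution $z_n$ to \eqref{eqz} by $\|z_n(0)\|=1$.

The sequence $r_n=z_n(1)-e^{\cL}z_n(0)$ is relatively compact in $X$. Indeed, its tails are uniformly small by \eqref{gain}. On compact sets $d_n$ is close to $1$ and uniformly Lipschitz in $y$, so the interior H\"older estimates for equations in divergence form apply.

Let $\psi$ solve $\psi_s+\cL^*\psi=0$ on $[0,1]$, with a fixed $\psi(1)\in C_c^{\infty}$, the adjoint being taken in $L^2(dy)$. Both $\psi$ and $\Delta\psi$ have Gaussian decay, uniformly in $n$. Since $d_n,c_n\to1$ boundedly and locally uniformly, \eqref{gain} yields
$$
\int r_n\psi(1)\,dy=\int_0^1\!\!\int z_n\big[2\beta(d_n-1)\Delta\psi+(c_n-1)\psi\big]\,dy\,ds\to0.
$$
Thus $r_n\to0$ in $X$.
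\end{proof}

\begin{lemma}[The quadratic modes dominate]\label{lem.cone}
If $w,\tilde w\in\cW_{\delta}(s_0)$, then for $s\geq s_0$
\begin{equation}\label{cone1}
\|(P_0+P_1)z(s)\|\leq\eta\|z(s)\|,
\end{equation}
\begin{equation}\label{cone2}
\|z(s)-P_2z(s)\|\leq\eta\|P_2z(s)\|+Ce^{-(s-s_0)/4}\|z(s_0)\|.
\end{equation}
\end{lemma}
\begin{proof}
Define
$$
\mathsf{p}_j=\|(I-Q_j)z\|_{\rho}, \qquad \mathsf{q}_j=\sup_{\theta\geq0}e^{-(1-(j+0.9)\beta)\theta}\|e^{\theta\cL}Q_jz\|.
$$
By \eqref{decay}, $\mathsf{p}_j+\mathsf{q}_j$ is equivalent to $\|z\|$. With $\eta$ as in Lemma \ref{lem.lin}, we have
\begin{equation}\label{pq}
\begin{split}
\mathsf{p}_j(s+1)&\geq e^{1-j\beta}\mathsf{p}_j(s)-C_j\eta(\mathsf{p}_j+\mathsf{q}_j)(s),\\
\mathsf{q}_j(s+1)&\leq e^{1-(j+0.9)\beta}\mathsf{q}_j(s)+C_j\eta(\mathsf{p}_j+\mathsf{q}_j)(s).
\end{split}
\end{equation}
Suppose that $\mathsf{p}_1(s)>\sqrt{\eta}\,\mathsf{q}_1(s)$ for some $s$. Then
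$$
\mathsf{p}_1(s+1)\geq(e^{1-\beta}-C\sqrt{\eta})\mathsf{p}_1(s)>(e^{1-1.9\beta}+C\eta)\mathsf{p}_1(s)\geq\sqrt{\eta}\,\mathsf{q}_1(s+1).
$$
By iteration $\mathsf{p}_1$ is unbounded, contradicting \eqref{bounds}. This proves \eqref{cone1}.

Next, since $1-2\beta>0$ and $1-2.9\beta<-0.3$, the quantity $g=\mathsf{q}_2-\sqrt{\eta}\,\mathsf{p}_2$ satisfies
$$
g(s+1)\leq(e^{-0.3}+C\eta)\mathsf{q}_2(s)-(\sqrt{\eta}-C\eta)\mathsf{p}_2(s)\leq e^{-1/4}g(s).
$$
Using \eqref{gain} on $[s_0,s_0+1]$, we find $\mathsf{q}_2(s)\leq\sqrt{\eta}\,\mathsf{p}_2(s)+Ce^{-(s-s_0)/4}\|z(s_0)\|$. Together with \eqref{cone1}, this gives \eqref{cone2}.
\end{proof}

For a symmetric matrix $A$, let $H_A(y)=y\cdot Ay-2\,{\rm tr}A$, and let $|A|$ be its operator norm. The range of $P_2$ consists of the polynomials $H_A$. Moreover,
\begin{equation}\label{square}
P_2(H_A^2)=8H_{A^2}.
\end{equation}
This follows by diagonalizing $A$ and using $(y_1^2-2)^2=(y_1^4-12y_1^2+12)+8(y_1^2-2)+8$. We associate to $w$ the matrix $A(s)$ defined by
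$$
P_2v(s)=-\frac{1}{4p}H_{A(s)}.
$$
It is of class $C^1$ in $s$. We denote by $\lambda_1\geq\cdots\geq\lambda_N$ the eigenvalues of $A/\eps$. We define $\tilde A$ from $\tilde w$ in the same way and put $B=A-\tilde A$.

\begin{proposition}[Reduced equation]\label{prop.ric}
Let $m\leq m(\delta)$. There is $S_1=S_1(N,p,m,\delta)$ such that, if $w,\tilde w\in\cW_{\delta}(s_0-S_1)$, then for $s\geq s_0$
\begin{equation}\label{size}
|A|\leq2\eps, \qquad \|v-P_2v\|\leq\eta\eps,
\end{equation}
\begin{equation}\label{eig}
|\lambda_i'-\eps\lambda_i(1-\lambda_i)|\leq\eta\eps \qquad {\rm a.e.}, \qquad 1\leq i\leq N,
\end{equation}
\begin{equation}\label{ric}
|B'-\eps B+A^2-\tilde A^2|\leq\eta\eps|B|+C\eps e^{-(s-s_0)/4}\|z(s_0)\|.
\end{equation}
\end{proposition}
\begin{proof}
Since $m\leq1+\delta$, we may assume that $\eps\leq\eta$.

\medskip

\noindent\textbf{Step 1. Projection of the equation.} Eq. \eqref{eqsim} reads
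\begin{equation}\label{eqv}
v_s=\cL v+2\beta\Delta g_1(v)+g_2(v),
\end{equation}
with $g_1(v)=((1+v)^m-1)/m-v$ and $g_2(v)=\alpha((1+v)^p-1-pv)$. On $[-1,M]$ we have
$$
|g_1'(v)|\leq C\eps|v|+Cv^2, \qquad |g_2'(v)-pv|\leq Cv^2.
$$
Put $\mu=\|v(s-1)\|+\|\tilde v(s-1)\|$, so that $\mu\leq\eta$. Lemma \ref{lem.point} gives $|v|+|\tilde v|\leq C\mu e^{|y|}$ at time $s$. Hence
$$
|g_1(v)-g_1(\tilde v)|+\Big|g_2(v)-g_2(\tilde v)-\frac p2(v+\tilde v)z\Big|\leq\eta\mu e^{2|y|}|z|.
$$
We also have
$$
(v+\tilde v)z=(P_2v)^2-(P_2\tilde v)^2+(v+\tilde v)(z-P_2z)+\big[(I-P_2)(v+\tilde v)\big]P_2z.
$$
We apply $P_2$ to the difference of the equations \eqref{eqv} for $v$ and $\tilde v$. The Laplacian is moved onto the test functions, which are polynomials times $\rho$. By \eqref{square}, the term $\frac p2(P_2v)^2$ contributes $-A^2$ to $A'$. We obtain
\begin{equation}\label{ric0}
\begin{split}
|B'-\eps B+A^2-\tilde A^2|&\leq C\mu\big(\eta\|z\|+\|z-P_2z\|\big)\\
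&\quad+C\big(\|v-P_2v\|+\|\tilde v-P_2\tilde v\|\big)|B|.
\end{split}
\end{equation}

\noindent\textbf{Step 2. The size of $A$.} Take $\tilde w\equiv1$. By \eqref{cone2}, after a waiting time independent of $w$ we have $\|v-P_2v\|\leq\eta(\eps+|A|)$. Lemma \ref{lem.lin} gives $|A(s)|\geq|A(s-1)|-\eta\|v(s-1)\|$. Therefore, one time unit later,
\begin{equation}\label{mu}
\|v(s-1)\|\leq C(\eps+|A(s)|),
\end{equation}
and \eqref{ric0} becomes $|A'-\eps A+A^2|\leq\eta(\eps+|A|)^2$. For small $h$, the map $A\mapsto A+h(\eps A-A^2)$ preserves the eigenvectors and the order of the eigenvalues. Weyl's inequality thus gives, almost everywhere,
\begin{equation}\label{eig0}
|\lambda_i'-\eps\lambda_i(1-\lambda_i)|\leq\eta\eps(1+r)^2, \qquad r:=\max_j|\lambda_j|.
\end{equation}

Suppose that $-\lambda_N>\max\{1,\lambda_1\}$ at some time. While this holds, $r=-\lambda_N$ and $r'\geq\eps r^2/2$, whereas the derivative of $\max\{1,\lambda_1\}$ is at most $4\eta\eps r^2$. So the inequality persists and $r$ blows up in finite time, which is impossible.

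Hence $r\leq\max\{1,\lambda_1\}$, and $\lambda_1'\leq-\eps\lambda_1^2/4$ whenever $\lambda_1\geq2$. After a further time $2/\eps$ we have $r\leq2$. This determines $S_1$ and proves \eqref{size} and \eqref{eig}.

\medskip

\noindent\textbf{Step 3. Conclusion.} For a general pair, \eqref{size} and \eqref{mu} give $\mu\leq C\eps$. Then \eqref{ric} follows from \eqref{ric0}, \eqref{size} and \eqref{cone2}.
\end{proof}

From now on $\eta\geq\eps$ is a single number for which all the statements of this section hold. We fix $\delta$ so small that the finitely many quantities $C\eta$ occurring below are small, and we set $m_0=m(\delta)$. For $m\leq m_0$, Proposition \ref{prop.ric} applies to $w_a$ at every blow-up point, with any
\begin{equation}\label{start}
s_0\geq S+S_1-\log T.
\end{equation}
This threshold depends on the solution only through $T$.

\section{Convergence to a profile. Proof of Theorem \ref{th.class}}\label{sec.class}

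Let $w\in\cW_{\delta}(s_0-S_1)$. By \eqref{eig}, each $\lambda_i$ decreases at speed at least $\eta\eps/2$ while it lies in $[-2,-2\eta]$ or in $[1+2\eta,2]$. It increases at speed at least $\eta\eps/2$ while it lies in $[2\eta,1-2\eta]$. Since $|\lambda_i|\leq2$, exactly one of the following holds:
\begin{itemize}
\item $|\lambda_i(s)|\leq2\eta$ for all $s\geq s_0$;
\item $\lambda_i$ exceeds $2\eta$ at some time and then, within a time $2/(\eta\eps)$, enters $[1-2\eta,1+2\eta]$ and remains there.
\end{itemize}
The interval $[1-3\eta,1+3\eta]$ is positively invariant as well. We call the number $k$ of eigenvalues of the second kind the \emph{rank} of $w$.

Consider now the stationary solutions $F_{\Pi}(y)=f_k(\ell|\Pi y|)/\kappa$, where $k={\rm rank}\,\Pi$. They come from solutions to Eq. \eqref{eq1} defined for all $t<T$ and blowing up at the origin. So $F_{\Pi}\in\cW_{\delta}(s_0)$ for every $s_0$. By symmetry, the matrix of $F_{\Pi}$ is $\eps\lambda^*\Pi$, where $\lambda^*$ depends on $\Pi$ only through $k$.

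If $k\geq1$, we apply \eqref{cone2} and \eqref{ric} to the pair $(F_{\Pi},1)$ and let $s_0\to-\infty$. The former gives $\lambda^*\neq0$, since $F_{\Pi}\not\equiv1$. The latter then gives
\begin{equation}\label{lstar}
|\lambda^*-1|\leq\eta.
\end{equation}
If $k=0$ we set $\lambda^*=1$.

\begin{proposition}\label{prop.conv}
Let $w\in\cW_{\delta}(s_0-S_1)$ have rank $k$, and let $s_2\geq s_0$ be such that $|\lambda_i(s_2)-1|\leq3\eta$ for $i\leq k$. Then there is a projection $\Pi$ of rank $k$ such that, for $s\geq s_2$,
\begin{equation}\label{conv}
|A(s)-\eps\lambda^*\Pi|\leq C\eta\eps e^{-\eps(s-s_2)/2}, \qquad \|w(s)-F_{\Pi}\|\leq C\eps e^{-\eps(s-s_2)/2}.
\end{equation}
\end{proposition}
\begin{proof}
We may assume that $s_2=0$. Let $\omega_i=\lambda_i-\lambda^*$ for $i\leq k$ and $\omega_i=\lambda_i$ for $i>k$. Then $\omega:=\max_i|\omega_i|\leq4\eta$ for $s\geq0$.

For every projection $\Pi$ of rank $k$ we have $\|w(0)-F_{\Pi}\|\leq C\eps$, by \eqref{size}. Thus \eqref{ric} holds with $\tilde w=F_{\Pi}$ and $B'=A'$, uniformly in $\Pi$. At each time $s$ we may therefore use it with the spectral projection of $A(s)$ corresponding to $\lambda_1,\ldots,\lambda_k$. For this choice $|B|=\eps\omega$, and $\eps B-A^2+\tilde A^2$ is a function of $A$, with eigenvalues
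$$
\eps^2(1-\lambda_i-\lambda^*)\omega_i \quad (i\leq k), \qquad \eps^2(1-\lambda_i)\omega_i \quad (i>k).
$$
It follows that
\begin{equation}\label{Aprime}
|A'|\leq C\eps^2\big(\omega+e^{-s/4}\big).
\end{equation}
Moreover, by Weyl's inequality as in \eqref{eig0},
$$
\omega_i'=\mp\eps\omega_i+O\big(\eta\eps\omega+\eps e^{-s/4}\big),
$$
with the minus sign for $i\leq k$ and the plus sign for $i>k$. We integrate the first $k$ equations from $0$, and the remaining ones from $+\infty$, which is allowed because $\omega$ is bounded. This gives
$$
\omega(s)\leq C\eta e^{-\eps s}+C\eta\eps\int_0^{\infty}e^{-\eps|s-s'|}\omega(s')\,ds'.
$$
The integral operator is positive. It has norm at most $C\eta<1/2$ both for the uniform norm and for the norm $\sup e^{\eps s/2}|\cdot|$. Iterating the inequality, we obtain $\omega(s)\leq C\eta e^{-\eps s/2}$.

By \eqref{Aprime}, $A(s)$ converges at the rate stated in \eqref{conv}. The limit has the eigenvalue $\eps\lambda^*$ with multiplicity $k$, and its other eigenvalues vanish, so it equals $\eps\lambda^*\Pi$ for some $\Pi$ of rank $k$. The second estimate in \eqref{conv} follows from \eqref{cone2}.
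\end{proof}

\begin{proof}[Proof of Theorem \ref{th.class}]
Let $a\in\Sigma(u)$. Proposition \ref{prop.conv} applies to $w_a$ with $s_2$ large, so $w_a(s)\to F_{\Pi}$ in $X$. By \eqref{bounds} the convergence is locally uniform. Different projections give different limits, and (a) follows. In particular, the rank of $a$ is the rank of $w_a$.

If $f\not\equiv0$ is a bounded profile, the corresponding self-similar solution blows up at the origin. Thus (b) is a special case of (a).
\end{proof}

\section{Generic blow-up. Proof of Theorem \ref{th.gen}}\label{sec.gen}

In the proof of density we shall add a small constant to the data, in order to remove the degeneracy. For this reason we establish stability under a convergence weaker than the uniform one.

\subsection{Stability}

\begin{lemma}\label{lem.cont}
Let $u_{0,n}\geq0$ be continuous, uniformly bounded, and converge locally uniformly to $u_0$, with $T=T(u_0)<\infty$. Assume that $u_{0,n}\leq h$ outside a fixed ball, for some $0<h<\kappa T^{-\alpha}$. Then $T_n:=T(u_{0,n})\to T$ and $u_n\to u$ locally uniformly in $\real^N\times(0,T)$. For large $n$, the sets $\Sigma(u_n)$ are non-empty, uniformly bounded, and contained in any given neighborhood of $\Sigma(u)$.
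\end{lemma}
\begin{proof}
Take a subsequence with $T_n\to T^*\in(0,\infty]$. By comparison near $t=0$ and Lemma \ref{lem.rate}, the $u_n$ are uniformly bounded on $[0,T']$ for each $T'<T^*$ and $n$ large. By \eqref{Kato} with the weight $e^{-\langle x\rangle}$ and Lemma \ref{lem.lip}, they converge locally uniformly to a solution on $(0,T^*)$ with initial condition $u_0$. So $T^*\leq T$ and the limit is $u$.

The spatially constant solution $\overline u$ with $\overline u(0)=h$ is bounded on $[0,T]$. Apply \eqref{Kato} to $u_n$ and $\overline u$ with the weight $e^{-\langle x-x_0\rangle}$. In view of Lemma \ref{lem.lip}, for each fixed $t\in(0,T^*)$ and large $n$ we get $u_n(x_0,t)\leq\overline u(T)+1$ for $x_0$ outside a ball independent of $n$. If $t$ is close to $T^*$, Lemma \ref{lem.nondeg} shows that $u_n$ is bounded up to time $T_n$ outside a fixed ball. Hence $\Sigma(u_n)$ is non-empty and lies in that ball.

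Let $a_n\in\Sigma(u_n)$, $a_n\to a$. By Proposition \ref{prop.close}, $u_n(a_n,t)\geq\frac{\kappa}{2}(T_n-t)^{-\alpha}$ when $T_n-t\leq e^{-S}T_n$. In the limit we find that $T^*=T$ and $a\in\Sigma(u)$.
\end{proof}

\begin{lemma}\label{lem.stab}
In the setting of Lemma \ref{lem.cont}, assume that $\Sigma(u)$ is a single point $a$, of rank $N$. Then, for large $n$, $\Sigma(u_n)$ is also a single point, of rank $N$.
\end{lemma}
\begin{proof}
Fix $s_2>S+S_1-\log T$ such that the matrix of $w_a$ satisfies $|A(s_2)-\eps I|\leq2\eta\eps$. Let $n$ be large. By Lemma \ref{lem.cont}, the rescaling of $u_n$ at any $b\in\Sigma(u_n)$ satisfies $|A-\eps I|\leq3\eta\eps$ at time $s_2$, and hence at all later times. So $b$ has rank $N$, and \eqref{size} gives
\begin{equation}\label{parab}
\Big\|v(s)+\frac{\eps}{4p}(|y|^2-2N)\Big\|\leq C\eta\eps, \qquad s\geq s_2.
\end{equation}
Suppose that $\Sigma(u_n)$ contains two points $b\neq b'$. Both are close to $a$, so $|b-b'|=\ell e^{-\beta s}$ for some $s\geq s_2$. At this time the two rescalings differ by a translation by a unit vector $e$. Then \eqref{parab} implies $\|2e\cdot y+1\|\leq C\eta$, which is false.
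\end{proof}

In particular, $\mathcal{G}$ is open in $\mathcal{C}$.

\subsection{Density}

Let $u_0\in\mathcal{C}$ with $T(u_0)<\infty$, and let $0<4h<\kappa T(u_0)^{-\alpha}$. Choose $0\leq\phi_0\in C_c^{\infty}$ with $|\phi_0-u_0|\leq h$. Let $Y$ be the closure of $C_c^{\infty}(\real^N)$ in the H\"older space $C_b^{2+1/2}(\real^N)$, which is a separable Banach space. Let $\mathcal{O}$ be the open ball of radius $h$ centered at $0$ in $Y$.

For $\phi\in\mathcal{O}$, denote by $u^{\phi}$ the solution with initial condition $\phi_0+3h+\phi$, and by $T_{\phi}$ its existence time. By comparison, $u^{\phi}\geq2h$ and $T_{\phi}\leq T(u_0)$. By Lemma \ref{lem.cont}, applied to a constant sequence, $\Sigma(u^{\phi})\neq\emptyset$.

It suffices to find $\phi\in\mathcal{O}$ for which $\Sigma(u^{\phi})$ is a single point of rank $N$. Indeed, by Lemma \ref{lem.stab} we may then cut off the initial condition far from the origin. This gives an element of $\mathcal{G}$ within distance $5h$ of $u_0$, and $h$ is arbitrarily small.

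We introduce \emph{bad configurations} $(\phi,\zeta)\in\mathcal{O}\times\real^q$ of $N+1$ types:
\begin{itemize}
\item type $k\in\{0,\ldots,N-1\}$: $\zeta=(T_{\phi},a)$, where $a\in\Sigma(u^{\phi})$ has rank $k$. Here $q=N+1$.
\item double type: $\zeta=(T_{\phi},a_1,a_2)$, where $a_1\neq a_2$ belong to $\Sigma(u^{\phi})$. Here $q=2N+1$.
\end{itemize}
Fix a bad configuration $(\bar\phi,\bar\zeta)$ and a large time $s_2>S+S_1-\log T_{\bar\phi}$. For any $(\phi,\zeta)$ near $(\bar\phi,\bar\zeta)$, bad or not, let $\Psi(\phi,\zeta)$ be the rescaling \eqref{simvar} of $u^{\phi}$ at $s=s_2$, with the time and center listed in $\zeta$. For the double type, $\Psi$ is the pair of rescalings. Thus $\Psi$ takes values in $X$, or in $X\times X$ with the sum norm. The equation is uniformly parabolic along $u^{\bar\phi}$, so $\Psi$ is of class $C^1$ by Schauder theory and the implicit function theorem.

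\medskip

\noindent\textbf{Step 1. Bad configurations satisfy $q+1$ constraints.} For the double type, let $E$ be the space of pairs of affine functions. For type $k$, let $\Pi$ be the projection given by Theorem \ref{th.class} for $(\bar\phi,\bar\zeta)$, put $\Pi^{\perp}=I-\Pi\neq0$, and let $E$ be spanned by the affine functions and $H_{\Pi^{\perp}}$. In both cases $\dim E=q+1$. Let $P$ be the $L^2_{\rho}$-orthogonal projection onto $E$.

We claim that, for any two bad configurations of the given type close to $(\bar\phi,\bar\zeta)$, the difference $z(s_2)$ of their images under $\Psi$ satisfies
\begin{equation}\label{constr}
\|Pz(s_2)\|\leq\tfrac14\|z(s_2)\|.
\end{equation}
For the double type this follows from \eqref{cone1}.

For type $k$, by \eqref{lstar} and \eqref{conv} we may take $s_2$ so large that the matrix of $(\bar\phi,\bar\zeta)$ at $s_2$ is within $2\eta\eps$ of $\eps\Pi$. The matrices $A$, $\tilde A$ of the two nearby configurations are then within $3\eta\eps$ of $\eps\Pi$ at $s_2$. Both configurations have rank $k$, so by Proposition \ref{prop.conv} these matrices stay within $C\eta\eps$ of $\eps\Pi$ for all $s\geq s_2$. Since $A^2-\tilde A^2=AB+B\tilde A$, estimate \eqref{ric} gives
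$$
B'=\eps(B-\Pi B-B\Pi)+\mathcal{E}, \qquad |\mathcal{E}|\leq C\eta\eps|B|+C\eps e^{-(s-s_2)/4}\|z(s_2)\|.
$$
The linear part multiplies the block $B_+=\Pi^{\perp}B\Pi^{\perp}$ by $\eps$, and the other blocks by $0$ or $-\eps$. Let $\Lambda=\sup_{s\geq s_2}e^{-\eps(s-s_2)/2}|B(s)|$, which is finite. We integrate the equation for $B_+$ from $+\infty$ and the other ones from $s_2$, and get
\begin{equation*}
\begin{split}
|B_+(s)|&\leq C\big(\eta\Lambda+\eps\|z(s_2)\|\big)e^{\eps(s-s_2)/2},\\
|B(s)-B_+(s)|&\leq C\big(\eta\Lambda+\|z(s_2)\|\big)e^{\eps(s-s_2)/2}.
\end{split}
\end{equation*}
Hence $\Lambda\leq C\|z(s_2)\|$ and $|B_+(s_2)|\leq C\eta\|z(s_2)\|$. The component of $z$ along $H_{\Pi^{\perp}}$ is a fixed multiple of ${\rm tr}\,B_+$. Together with \eqref{cone1}, this proves \eqref{constr}.

\medskip

\noindent\textbf{Step 2. The data move all the constraints.} The derivative of $u=u^{\phi}$ with respect to $\phi$ at $\bar\phi$ is given by the linear equation
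$$
Z_t=\Delta(mu^{m-1}Z)+pu^{p-1}Z.
$$
Let $t_2=T_{\bar\phi}-e^{-s_2}$. On $[0,t_2]$ the coefficient $mu^{m-1}$ is bounded above and below and has bounded first derivatives in $x$ and $t$. So the adjoint equation has the backward uniqueness property in $L^2(\real^N)$ \cite{LM60}. Consequently, the set $\{Z(t_2):Z(0)\in C_c^{\infty}\}$ is dense in $L^2(\real^N)$. In turn, $L^2(\real^N)$ is continuously and densely embedded in $X$.

Thus, for any $c_1>0$, there is a linear map $J:E\to C_c^{\infty}$ with
\begin{equation}\label{control}
\|D_{\phi}\Psi(\bar\phi,\bar\zeta)J\theta-\theta\|\leq c_1\|\theta\|, \qquad \theta\in E.
\end{equation}
For the double type, we first truncate the two affine functions to a large ball in $y$ and place them around the two centers. In the variable $y$, the distance between the centers tends to infinity with $s_2$. For $s_2$ large, each truncated function is therefore negligible in the norm attached to the other center, and we approximate their sum in $L^2$. We fix $c_1=1/(8(1+\|P\|))$, where $\|P\|$ is the operator norm.

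\medskip

\noindent\textbf{Step 3. Counting dimensions.} Let $(\phi+J\theta,\zeta)$ and $(\phi'+J\theta',\zeta')$ be bad configurations of the given type in a small ball around $(\bar\phi,\bar\zeta)$. By \eqref{control} and the continuity of $D\Psi$,
$$
\|z(s_2)-(\theta-\theta')\|\leq2c_1\|\theta-\theta'\|+C'\big(\|\phi-\phi'\|_Y+|\zeta-\zeta'|\big),
$$
where $C'$ depends on $(\bar\phi,\bar\zeta)$ and $s_2$. Since $P(\theta-\theta')=\theta-\theta'$, we infer from \eqref{constr} that
\begin{equation}\label{lipgraph}
\|\theta-\theta'\|\leq C''\big(\|\phi-\phi'\|_Y+|\zeta-\zeta'|\big).
\end{equation}

Let $\Gamma$ be the closure of this set of bad configurations. Inequality \eqref{lipgraph} extends to $\Gamma$. The projection $\Gamma_Y$ of $\Gamma$ to $Y$ is closed, because $\zeta$ ranges in a compact set. Taking $\phi'=\phi$ in \eqref{lipgraph}, we see that $\{\theta\in E:\phi+J\theta\in\Gamma_Y\}$ is a Lipschitz image of a subset of $\real^q$. It has measure zero in $E$, since $\dim E=q+1$. As $\phi$ is arbitrary, $\Gamma_Y$ has empty interior.

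The space $Y\times\real^q$ is separable, so countably many such balls cover all the bad configurations of each type. By Baire's theorem, some $\phi\in\mathcal{O}$ occurs in no bad configuration. For this $\phi$, the non-empty set $\Sigma(u^{\phi})$ is a single point of rank $N$. This proves the density of $\mathcal{G}$.

\subsection{The final profile}

Let $u_0\in\mathcal{G}$. Bounded local solutions have an interior modulus of continuity which holds up to the final time and, for fixed $m$, depends only on their bound \cite{DB83}. So $u(x,T)$ exists for $x\neq a$.

By Theorem \ref{th.class}, the functions $u_{\lambda}(x,t)=\lambda^{\alpha}u(a+\lambda^{\beta}x,T+\lambda t)$ converge to $|t|^{-\alpha}f_N(|x||t|^{-\beta})$ as $\lambda\to0$, locally uniformly for $t<0$. Since $f_N$ vanishes at infinity, Lemma \ref{lem.nondeg} applies to $u_{\lambda}$, for small $\lambda$, at all points of the unit sphere and at one fixed time close to zero. Hence the $u_{\lambda}$ are uniformly bounded near the sphere up to $t=0$, and therefore equicontinuous there. By \eqref{tail} and the identity $\alpha/\beta=2/(p-m)$, we get $u_{\lambda}(x,0)\to L_N$ uniformly for $|x|=1$. This is \eqref{final}, and the proof of Theorem \ref{th.gen} is complete. \qed

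\section{The blow-up set. Proof of Theorem \ref{th.set}}\label{sec.set}

In this section $m$ is fixed, and constants may depend on it. A unit vector $e$ is \emph{tangent} to $\Sigma(u)$ at $a$ if $e_n=(b_n-a)/|b_n-a|\to e$ for some $b_n\in\Sigma(u)\setminus\{a\}$ with $b_n\to a$. Given $R>0$, define $s_n\to\infty$ by $|b_n-a|=\ell Re^{-\beta s_n}$. Then
\begin{equation}\label{shift}
w_{b_n}(y,s_n)=w_a(y+Re_n,s_n).
\end{equation}
Setting $y=0$ and using Proposition \ref{prop.close}, we find $|F_{\Pi}(Re)-1|\leq\delta$ for all $R>0$. If $a$ has rank $k\geq1$, then \eqref{tail} forces
\begin{equation}\label{tangent}
\Pi e=0 \qquad \text{for every tangent vector } e \text{ at } a.
\end{equation}

Points of rank zero require more work. At such a point $v=w_a-1$ decays exponentially in $X$, by \eqref{conv}. We define
$$
\nu=\sup\{\nu'>0:\|v(s)\|=O(e^{-\nu's})\}\in(0,\infty].
$$

\begin{lemma}[Finite order]\label{lem.finite}
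If $\nu<\infty$, then all tangent vectors at $a$ are zeros of one non-zero homogeneous polynomial.
\end{lemma}
\begin{proof}
In \eqref{eqv} we have $|g_1(v)|+|g_2(v)|\leq Cv^2$. By Lemma \ref{lem.point},
$$
(P_iv)'=(1-i\beta)P_iv+O(\|v(s-1)\|^2).
$$
Hence $P_iv=e^{(1-i\beta)s}H_i+O(e^{-3\nu s/2})$ for some $H_i$ in the range of $P_i$, possibly zero.

Fix $n$ with $(n+0.9)\beta-1>2\nu$. For every $\delta'>0$ we have $w_a\in\cW_{\delta'}(s)$ when $s$ is large. So \eqref{pq}, with $z=v$, gives
$$
\mathsf{q}_n(s+1)\leq(e^{-2\nu}+o(1))\mathsf{q}_n(s)+o(1)\mathsf{p}_n(s).
$$
Thus $\mathsf{p}_n=O(e^{-\nu's})$ implies $\mathsf{q}_n=o(e^{-\nu's})$, for any $\nu'<2\nu$. By the definition of $\nu$, there must be a first $j\leq n$ with $H_j\neq0$, and $j\beta-1=\nu$. Moreover, $e^{\nu s}v(s)\to H_j$ in $X$.

Let $e$ be tangent at $a$. We apply \eqref{cone1} to the pair $(w_{b_n},1)$ and pass to the limit using \eqref{shift}. It follows that $H=R^{-j}H_j(\cdot+Re)$ satisfies $\|(P_0+P_1)H\|\leq\eta\|H\|$ for each $R>0$. As $R\to\infty$, $H$ converges in $X$ to the constant $\mathcal{H}(e)$, where $\mathcal{H}\neq0$ is the homogeneous part of degree $j$ of $H_j$. Since $\eta<1$, this constant vanishes.
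\end{proof}

The case $\nu=\infty$ calls for unique continuation. The usual theorems do not apply directly, since the rescaled equation may degenerate at points $x$ that approach $a$. We use a Carleman inequality with exponents between the eigenvalues, as in \cite{Es00}, within a continuity argument.

\begin{lemma}[Infinite order]\label{lem.infinite}
If $\nu=\infty$, then $a$ is an interior point of $\Sigma(u)$.
\end{lemma}
\begin{proof}
\textbf{Step 1. Flatness on expanding balls.} Let $I_n=\int|v|\langle y\rangle^{-n}dy$, with $n>N$. By \eqref{Kato2}, $I_n'\leq(C-\beta n)I_n+C_n\|v\|$, where $C$ does not depend on $n$. Hence $I_n=O(e^{(C-\beta n)s})$. The Lipschitz bound gives $|v(y,s)|^{N+1}\leq C\int_{|y'-y|\leq1}|v(y',s)|\,dy'$. Taking $n$ large, we deduce that
\begin{equation}\label{flat}
\sup\big\{|v(y,s)|:|y|\leq e^{(\beta-\theta)s}\big\}=O(e^{-Ks}) \qquad \text{for all } \theta\in(0,\beta), \ K>0.
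\end{equation}

\noindent\textbf{Step 2. A continuity argument.} For a large $s_*$ and $\theta\in(0,1/8]$, set
$$
R(s)=R_{\theta}(s)=e^{-s_*/8}\Big(1+\frac1s\Big)e^{(\beta-\theta)s}, \qquad s\geq s_*.
$$
Then $e^{s/5}\leq R(s)\leq e^{s/2}$. Consider the property
\begin{equation}\label{boot}
|v(y,s)|\leq e^{-2s} \qquad {\rm for} \ |y|\leq R_{\theta}(s), \ s\geq s_*.
\end{equation}
By \eqref{flat} it holds for $\theta=1/8$. Also by \eqref{flat}, the better bound $\frac12e^{-2s}$ holds for $s\in[s_*,s_*+8]$ and all $\theta$. It holds as well for all large $s$, locally uniformly in $\theta>0$.

We show below that, if $s_*$ is large enough, independently of $\theta$, then \eqref{boot} implies the better bound for all $s\geq s_*+8$. The set of $\theta$ satisfying \eqref{boot} is then open and closed in $(0,1/8]$. Letting $\theta\to0$, we obtain $|v|\leq e^{-2s}$ for $|y|<e^{-s_*/8}e^{\beta s}$. So every $x$ with $|x-a|<\ell e^{-s_*/8}$ is a blow-up point, as claimed.

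\medskip

\noindent\textbf{Step 3. A Carleman estimate.} Assume \eqref{boot} and fix $\bar s\geq s_*+6$. Let $\chi$ be the product of a standard cut-off in $|y|-R(s)$ and one in $s$. We take it supported in $\{|y|\leq R(s)-1,\ s\geq\bar s-5\}$ and equal to $1$ in $\{|y|\leq R(s)-2,\ s\geq\bar s-4\}$.

The function $R(s)e^{-\beta s}$ is decreasing. So, after recentering at any point of the support of $\chi$, the bound \eqref{boot} is available in a backward cylinder of radius $1/2$ and height $1$. Interior estimates give $|\nabla v|\leq Ce^{-2s}$ on this support. We write \eqref{eqv} as
$$
v_s-\cL v=2\beta(w^{m-1}-1)\Delta v+2\beta(m-1)w^{m-2}|\nabla v|^2+g_2(v).
$$
On the support of $\chi$, the right hand side is a combination of $\Delta v$, $\nabla v$ and $v$ with coefficients $O(e^{-2s})$.

Let $\phi=\chi v$ and $\Phi(s)=(R(s)-3)^2/8$. The terms produced by the spatial cut-off have $L^2_{\rho}$-norm at most $CR^{1+N/2}e^{-(R-2)^2/8}\leq e^{-s-\Phi}$. Using the identity $\|\nabla^2\phi\|_{\rho}^2+\frac12\|\nabla\phi\|_{\rho}^2=\|\cL_0\phi\|_{\rho}^2$, we get
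\begin{equation}\label{ineq}
\|\phi_s-\cL\phi\|_{\rho}\leq Ce^{-2s}\|(2-\cL)\phi\|_{\rho}+C\mathbf{1}_{[\bar s-5,\bar s-4]}(s)+e^{-s-\Phi(s)}.
\end{equation}

For $s_*$ large, $\Phi$ is convex and $\Phi/2\leq\Phi'\leq e^s$. Choose $\gamma$ with $|\gamma-\Phi'(\bar s)|\leq1/4$ and $\gamma+1\in\beta(\mathbb{N}+\frac12)$. Put $\psi=e^{\gamma(s-\bar s)}\phi$. By \eqref{flat} and interior estimates, all the integrals below are finite. The spectrum of $\cL+\gamma$ is at distance $\beta/2$ from zero, so
$$
\|\psi\|_{\rho}+\gamma^{-1}\|(2-\cL)\psi\|_{\rho}\leq C\|(\cL+\gamma)\psi\|_{\rho}.
$$
Since $\cL$ is self-adjoint,
$$
\int\|(\cL+\gamma)\psi\|_{\rho}^2\,ds\leq\int\|\psi_s-(\cL+\gamma)\psi\|_{\rho}^2\,ds=\int e^{2\gamma(s-\bar s)}\|\phi_s-\cL\phi\|_{\rho}^2\,ds.
$$
We insert \eqref{ineq}. Its first term is absorbed, because $\gamma e^{-2(\bar s-5)}\leq Ce^{-\bar s}$. For the second we use $4\gamma\geq\Phi(\bar s)$. For the third, convexity gives $\gamma(s-\bar s)-\Phi(s)\leq-\Phi(\bar s)+|s-\bar s|/4$. We conclude that
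\begin{equation}\label{carl}
\int\|\psi\|_{\rho}^2\,ds\leq Ce^{-2\Phi(\bar s)}.
\end{equation}

\noindent\textbf{Step 4. Improvement of \eqref{boot}.} Let $\bar R=R(\bar s)$. By \eqref{carl} there is $s'\in[\bar s,\bar s+1/\bar R]$ with $\|\phi(s')\|_{\rho}^2\leq C\bar Re^{-(\bar R-3)^2/4}$. Therefore
$$
\int_{|y|\leq\bar R-4}v(y,s')^2\,dy\leq C\bar Re^{-\bar R/2}.
$$
Any $y$ with $|y|\leq R(\bar s+2)$ can be written as $y_0e^{\beta(\bar s+2-s')}$, where
$$
|y_0|\leq\bar R\Big(1-\frac{2}{(\bar s+1)(\bar s+2)}\Big)e^{\beta/\bar R}\leq\bar R-4-\frac{\bar R}{\bar s^2}.
$$
Lemma \ref{lem.point}, applied from time $s'$, and the bound $\bar R\geq e^{\bar s/5}$ now yield
$$
|v(y,\bar s+2)|\leq C\bar R^{1/2}e^{-\bar R/4}+Ce^{-\bar R/(2\bar s^2)}\leq\tfrac12e^{-2(\bar s+2)}.
$$
This is the improvement required in Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.set}]
By \eqref{tangent} and the last two lemmas, at each boundary point of the closed set $\Sigma(u)$ the tangent vectors are zeros of a non-zero homogeneous polynomial. Assume that $\Sigma(u)\neq\real^N$. If $\Sigma(u)$ had an interior point, the largest ball centered there and contained in $\Sigma(u)$ would touch $\partial\Sigma(u)$. At the touching point a whole hemisphere of vectors would be tangent, which is impossible. So $\Sigma(u)=\partial\Sigma(u)$.

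It follows that each $a\in\Sigma(u)$ is the vertex of an open double cone that does not meet $\Sigma(u)$ near $a$. If $a$ has rank $k\geq1$, then by \eqref{tangent} this cone can be taken around a $k$-dimensional subspace. The cones and the radii can be chosen from a countable family. The points sharing the same choice lie locally on a Lipschitz graph of dimension $N-1$, respectively $N-k$ (see the proof of \cite[Lemma 15.13]{Ma95}). A point of rank $N$ has no tangent vectors, so it is isolated.
\end{proof}

\section{The weighted source. Proof of Theorem \ref{th.weight}}\label{sec.weight}

Multiplying $x-a$ by $K^{1/2}$ and $t$ by $K$, we reduce to the equation $u_t=\Delta u^m+V(x)u^p$ in a ball centered at $a$. Here $V$ is smooth, $V(a)=1$ and $1/2\leq V\leq3/2$. This change of variables accounts for the powers of $K$ in the statement.

\medskip

\noindent\textbf{Step 1. Limits of the rescaled solution.} We first observe that $u\leq C_u(T-t)^{-\alpha}$ near $(a,T)$, as in \cite{PQS07, AS10}. Otherwise, we apply the doubling lemma to $u^{(p-m)/2}$, with the distance $|x-x'|+|t-t'|^{\beta}$, and rescale. The continuity estimates of \cite{DB83} then produce a bounded non-trivial solution to Eq. \eqref{eq1} in $\real^N\times\real$, which Lemma \ref{lem.rate} excludes.

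Using \cite{DB83} again, for any $s_n\to\infty$ a subsequence of $w_a(\cdot,s_n+\cdot)$ converges locally uniformly to a bounded solution $W$ to \eqref{eqsim} in $\real^N\times\real$. The proof of Lemma \ref{lem.nondeg} is local, and it remains valid when $-1$ is replaced by $-V\geq-3/2$ in \eqref{eqU}, with $R_0$ depending on $C_u$. Since $a$ is a blow-up point, we get $\max_{|y|\leq R_0}W(y,s)\geq4^{-\alpha}$ for all $s$. So $W$ corresponds to a solution to Eq. \eqref{eq1} that is defined for all $t<T$ and blows up at the origin. By Proposition \ref{prop.close}, $W\in\cW_{\delta}(s_0)$ for every $s_0$.

\medskip

\noindent\textbf{Step 2. All the limits are profiles of the same rank.} Define the eigenvalues $\lambda_i(s)$ for $w_a$, after replacing it by $1$ outside a small fixed ball in the variable $x$. Along the above subsequences, $\lambda_i(s_n+\cdot)$ converges locally uniformly to the corresponding eigenvalue of $W$.

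By \eqref{eig}, an eigenvalue of $W$ that is at least $1/2$ at time $0$ is larger than $1/2$ on $[1,2]$. By compactness, for all large $s$ the inequality $\lambda_i(s)\geq1/2$ implies that $\lambda_i\geq1/2$ on $[s+1,s+2]$, and hence on $[s+1,\infty)$. Thus there is $k$ such that, for every limit $W$ and at all times $s\in\real$, the first $k$ eigenvalues are at least $1/2$ and the others are at most $1/2$.

By the alternative at the beginning of Section \ref{sec.class}, $W$ has rank $k$ and its first $k$ eigenvalues lie in $[1-2\eta,1+2\eta]$ at all times. Letting $s_2\to-\infty$ in \eqref{conv}, we obtain $W=F_{\Pi}$ for some $\Pi$ of rank $k$. This proves Theorem \ref{th.weight}. \qed

\end{document}
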